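\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fii}{\mathfrak i}
\newcommand{\cV}{\mathcal V}

\title{Collapsing, minimal volume and slopes of local flows\\ in dimensions five and six}
\author{Claude}
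\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small
\noindent\textsc{Résumé.---}
Toute variété fermée de dimension 5 munie d'une F-structure de rang positif admet une F-structure polarisée, ce qui démontre en cette dimension la conjecture de Gromov sur l'isolement du volume minimal nul. En dimension 6, il existe au contraire une variété fermée de volume minimal nul sans F-structure polarisée.

\medskip
\noindent\textsc{Abstract.---}
A closed manifold with a polarized F-structure has zero minimal volume. We find the first dimension in which the converse fails. In dimension~5, every closed manifold with an F-structure of positive rank carries a polarized one, so Gromov's gap conjecture for the minimal volume holds in this dimension. In dimension~6, and in every dimension at least~8, there is a closed manifold of zero minimal volume with no polarized F-structure. Both proofs rest on the slope of the local flows along the singular orbits. An appendix collects the properties of the modular group that we need.

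\medskip
\noindent Keywords: collapsing, minimal volume, F-structures, Riemannian flows, basic forms.
}

\section{Introduction}

Shrinking a bundle-like metric along the leaves of a Riemannian flow makes the volume tend to zero, and Carrière \cite{Ca84} showed that the sectional curvature stays bounded. The closures of the leaves are tori on which the flow is linear. Jammes \cite{Ja10} found that the Diophantine properties of its slope govern the geometry of this collapse and the rate at which the small eigenvalues of the Hodge Laplacian decay. One would like to know how far flows of this kind account for all collapses of the volume.

The framework is due to Cheeger and Gromov. The \emph{minimal volume} $\MinVol(M)$ of a closed manifold is the infimum of the volumes of the metrics with $|K|\le1$ \cite{Gr82}. An \emph{F-structure} is a compatible system of local torus actions. It has \emph{positive rank} if no orbit is a point, and it is \emph{polarized} if the actions are locally free. A manifold with $|K|\le1$ whose injectivity radius is everywhere below a dimensional constant has an F-structure of positive rank \cite{CG90}. A manifold with a polarized F-structure has zero minimal volume \cite{CG86}. The following problem lies between these two theorems.

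\begin{question}\label{q}
Let $M$ be a closed $n$-manifold whose minimal volume is sufficiently small in terms of $n$. Is its minimal volume zero? Does it carry a polarized F-structure?
\end{question}

The first part is Gromov's gap conjecture, and it would follow from a positive answer to the second. Both answers are positive for $n\le3$ by the work of Cheeger and Gromov, and for $n=4$ by Rong \cite{Ro93}. In higher dimensions they are known to be positive under additional assumptions. Cheeger and Rong \cite{CR96} assume a bound on the diameter, on which the required smallness then depends. Cao, Cheeger and Rong \cite{CCR01} assume nonpositive curvature. See \cite{Ro02} for a survey. Song \cite[\S1.2]{So21}, referring to \cite[Remark 4.1]{CG86}, expects the second answer to be negative in general. We know of no example in the literature.

The difficulty comes from flows whose slope varies from point to point.

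\begin{example}\label{ex:intro}
Let $\Sigma$ be a closed surface and $y:\Sigma\to\R/\Z$ a map that is not null-homotopic. Consider the circle bundle over $\Sigma\times S^1$ with connection form $dz-y\,dx$, and let $M^5$ be the associated $S^2$-bundle. Over each point of $\Sigma$, the field $\partial_x+y\partial_z$ is an isometric flow of slope $y$ on $S^1\times S^2$. The fields $\partial_x$ and $\partial_z$ define an F-structure of positive rank, which is not locally free along the poles.

A polarized substructure would select along the poles a line $\R(\partial_x+c\partial_z)$ with $c$ locally constant. There is none, because the holonomy shifts $c$ by the periods of $dy$. However, we can deform $y$ so that it is constant outside a few annuli, and so that it is invariant under their rotations. Over each annulus, the rotation then provides a new circle action, which can be used in place of the flow.
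\end{example}

We show that in dimension 5 this remedy is always available. No assumption on the volume is needed.

\begin{theorem}\label{th:5}
A closed $5$-manifold that admits an F-structure of positive rank admits a polarized F-structure.
\end{theorem}

\begin{corollary}\label{cor:gap}
There are constants $i_0,v_0>0$ such that the following are equivalent for a closed $5$-manifold $M$:
\begin{enumerate}
\item $\MinVol(M)<v_0$;
\item $M$ has a metric with $|K|\le1$ and injectivity radius everywhere less than $i_0$;
\item $M$ has a polarized F-structure;
\item $\MinVol(M)=0$.
\end{enumerate}
In particular, Gromov's gap conjecture holds in dimension $5$.
\end{corollary}

\begin{remark}\label{rq:dim}
The analogue of Theorem~\ref{th:5} is false for $n=4$ and for $n\ge6$ (see \S\ref{s:high}). In \cite[\S1.d]{Ro02} its failure is stated for all $n\ge4$; the value $n=5$ has to be excluded. What remains true in dimension 5 is that a given structure may have no polarized substructure, as in Example~\ref{ex:intro}.
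\end{remark}

In dimension 6 the singular orbits can be 2-tori forming a two-parameter family. The slope is then a point of a 2-torus, defined only up to the action of $\SL_2(\Z)$. The volume needed to accommodate a varying slope is controlled by the area that it sweeps out. Since the action is ergodic, regions swept out with opposite orientations can be cancelled against each other up to an arbitrarily small error. A cohomological obstruction can nevertheless forbid an exact cancellation.

\begin{theorem}\label{th:6}
For $n=6$ and for every $n\ge8$, there is a closed orientable $n$-manifold with zero minimal volume that admits no polarized F-structure.
\end{theorem}

Thus zero minimal volume is equivalent to the existence of a polarized F-structure in all dimensions up to 5, and 6 is the first dimension in which it is not.

\begin{remark}
By \cite{CR96}, the diameter of these examples tends to infinity along every volume collapse with bounded curvature. We do not decide the second part of Question~\ref{q} for $n=7$, and we prove nothing about the gap conjecture for $n\ge6$.
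\end{remark}

Several ingredients come from earlier work. Changing the polarization from one region to another is central in \cite{Ro93} and \cite{CR96}. Lemma~\ref{l:collapse} is the construction of \cite[\S3]{CG86}, and Lemmas~\ref{l:conn} and~\ref{l:res} follow Bott's method \cite{Bo67}. Lemma~\ref{l:hyp} is a form of Gromov's principle that bounded classes ignore amenable subgroups \cite{Gr82}. Circle bundles whose holonomy varies along a family of tori appear in Januszkiewicz's example \cite[Example~1.9]{CG86}.

Section~\ref{s:coh} establishes the cohomological obstruction, and Section~\ref{s:geo} the volume estimates. Theorem~\ref{th:5} and Corollary~\ref{cor:gap} are proved in Section~\ref{s:five}. The examples of Theorem~\ref{th:6} are constructed in Section~\ref{s:ex}, using two lemmas proved in the appendix.

\section{Cohomology of polarized structures}\label{s:coh}

\subsection{Atlases}

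Let $U$ be an open subset of a closed manifold $M^n$. A \emph{pure structure} of rank $k\ge1$ on $U$ is a locally constant sheaf $\ft$ of Lie algebras of vector fields with the following property. Each point has a neighbourhood in $U$ with a finite normal covering on which $\ft$ lifts to the Lie algebra of an effective $T^k$-action.

The orbits of $\ft$ are finitely covered by tori, and the holonomy of $\ft$ along each of them is finite. A union of orbits is called \emph{saturated}. Orbits have saturated tubular neighbourhoods, and there are partitions of unity constant on the orbits. The \emph{singular set} consists of the points $x$ at which a nonzero element of $\ft_x$ vanishes. Outside it, $\ft$ is \emph{locally free}.

An \emph{atlas} is a finite cover of $M$ by \emph{charts} $(U_\alpha,\ft_\alpha)$, each a pure structure, together with a metric $g$ for which all sections of the $\ft_\alpha$ are Killing fields, such that:
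\begin{itemize}
\item[(A1)] at each point of $U_\alpha\cap U_\beta$, the algebras $\ft_\alpha$ and $\ft_\beta$ are \emph{comparable}, meaning that one contains the other;
\item[(A2)] $U_\alpha\cap U_\beta$ is saturated for $\ft_\beta$, for all $\alpha$ and $\beta$.
\end{itemize}
This is the description of an F-structure by a regular atlas and an invariant metric \cite[\S1]{CG86}, and we work with it throughout. The atlas has positive rank if every point is moved by some chart. It is polarized if all charts are locally free.

Charts of equal rank agree where they overlap. We always merge them, and write $(U_k,\ft_k)$ for the chart of rank $k$. If the atlas has positive rank, we may delete from $U_k$ the points where all of $\ft_k$ vanishes. Condition (A2) persists because the local actions commute.

On the universal covering of a component of $U_k$, the sheaf $\ft_k$ becomes an algebra of complete Killing fields. Those whose time-one map is a deck transformation form a lattice. Indeed, this group contains the lattice of each local torus action, and it is discrete because these actions are effective. It is preserved by the holonomy.

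A \emph{subsystem} of $\ft_k$ over a saturated set is a locally constant family of subspaces that are rational for this lattice. A nonzero subsystem over an open set is a pure structure. A subsystem over a compact set extends to a neighbourhood. Along an orbit, the isotropy algebras form a subsystem, and every subsystem has a complementary one because the holonomy is finite.

\begin{lemma}\label{l:cut}
For any atlas there are smooth functions $f_k:M\to[0,1]$, with compact support in $U_k$, such that:
\begin{enumerate}
\item for all $j$ and $k$, the function $f_j$ is $\ft_k$-invariant near $\supp f_k$;
\item the interiors $U_k'$ of the sets $\{f_k=1\}$ cover $M$.
\end{enumerate}
In particular the $(U_k',\ft_k)$ form an atlas, with $\overline{U_k'}\subset U_k$.
\end{lemma}

\begin{proof}
Let $d_k$ be the distance to $M\setminus U_k$. The function $\min(d_j,d_k)$ is $\ft_k$-invariant on $U_k$. To see this, lift it to the universal covering of a component of $U_j\cap U_k$. There it is the largest radius up to which all geodesics from a point are defined, and by (A2) the sheaf $\ft_k$ integrates to isometries.

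Choose $\epsilon_k>0$ with $\epsilon_{k+1}\ge10\epsilon_k$, so small that the sets $\{d_k>3\epsilon_k\}$ cover $M$. Let $f_k$ be the average of the indicator function of $\{d_k>2\epsilon_k\}$ against a smooth radial kernel. The radius of the kernel is taken less than $\epsilon_1/10$ and less than the injectivity radius. Then $f_k$ is $\ft_k$-invariant, hence also $\ft_j$-invariant on $U_j$ for $j<k$. For $j<k$, the set $\{d_j>2\epsilon_j\}$ is $\ft_k$-invariant within $\{d_k>\epsilon_k\}$. So $f_j$ is $\ft_k$-invariant near $\supp f_k$.
\end{proof}

Passing to the $U_k'$ will be called \emph{shrinking} the atlas. We also use the partition of unity
\begin{equation}\label{e:chi}
\chi_k=f_k\prod_{j>k}(1-f_j).
\end{equation}
On $U_j'$, the function $\chi_k$ vanishes for $k<j$ and is $\ft_j$-invariant for $k\ge j$.

\subsection{Basic forms}

A form $\omega$ is \emph{basic} for an atlas if $\iota_X\omega=\iota_Xd\omega=0$ for every local section $X$ of every chart. A connection $\nabla$ on $TM$ is \emph{basic} if it is invariant under these fields and satisfies $\nabla_XW=[X,W]$. Its curvature then satisfies $R(X,\cdot)=\mathcal L_X\nabla=0$, so its Pontryagin forms are basic.

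\begin{lemma}\label{l:conn}
After shrinking the atlas, there is a basic connection over the open set where all charts are locally free.
\end{lemma}

\begin{proof}
Let $D$ be the Levi-Civita connection. For a vector $v$ at a nonsingular point of $U_k$, let $X_k(v)$ be the germ in $\ft_k$ whose value is the orthogonal projection of $v$ to the orbit. The connection $\nabla^k_vW=D_vW-D_WX_k(v)$ is basic for $\ft_k$, hence for the charts of lower rank. Take $\sum\chi_k\nabla^k$.
\end{proof}

Let $Z\subset M$ be a closed submanifold of codimension 2 with oriented normal bundle $L$. An atlas is \emph{adapted to $Z$} if all charts are locally free outside $Z$, and if on some tubular neighbourhood of $Z$ the only chart is the rotation of $L$.

\begin{lemma}\label{l:res}
Suppose that $M$ is oriented and has an atlas adapted to $Z$. Let $\zeta$ be a closed basic $(n-4)$-form that is pulled back from $Z$ on the tubular neighbourhood. Then
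\[
\int_Mp_1(M)\wedge\zeta=\pm\int_Ze(L)\wedge\zeta .
\]
\end{lemma}

\begin{proof}
On the tube $\pi:\mathcal N\to Z$ we have $TM=\pi^*TZ\oplus\pi^*L$. Give the first summand a pulled-back connection. Give the second a metric connection for which the radial unit section is parallel outside a smaller tube $\mathcal N'$; its Euler form $\tau$ is a Thom form. The sum is basic on $\mathcal N\setminus\mathcal N'$, and we patch it there with the connection of Lemma~\ref{l:conn} by a radial cut-off.

Outside $\mathcal N'$ the form $p_1\wedge\zeta$ is basic of top degree, hence zero. On $\mathcal N'$ we have $p_1=\pi^*p_1(Z)+\tau^2$. The first term contributes nothing for reasons of degree, and the second contributes $\pm\int_Ze(L)\wedge\zeta$.
\end{proof}

\begin{lemma}\label{l:hyp}
Let $\psi:M\to H$ be a smooth map to a closed oriented hyperbolic manifold of dimension $d\ge2$. After shrinking the atlas, the pull-back of the volume class of $H$ has a basic representative.
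\end{lemma}

\begin{proof}
The holonomy of $H$ defines a flat bundle over $M$ whose fibre is the closed ball $\overline{\mathbb H}{}^d$. Suppose given a finite partition of unity $(\kappa_a)$, and a flat section $q_a$ of this bundle near each $\supp\kappa_a$. The signed volume of geodesic simplices, ideal or not, is a cocycle. So the form
\[
\beta=\sum_{a_0,\dots,a_d}\operatorname{vol}(q_{a_0},\dots,q_{a_d})\,
\kappa_{a_0}\,d\kappa_{a_1}\wedge\dots\wedge d\kappa_{a_d}
\]
is closed; it is the de Rham form of a \v Cech cocycle. Its class does not depend on the data, as one sees by using the partition $((1-t)\kappa_a,t\kappa'_b)$ on $M\times[0,1]$. For the data pulled back from the open stars and the vertices of a geodesic triangulation of $H$, it is the pull-back of the volume class, up to sign.

A tubular neighbourhood of an orbit has virtually abelian fundamental group. The image of this group in $\pi_1H$ is therefore trivial or cyclic, and fixes a point of $\overline{\mathbb H}{}^d$. So a flat section exists over the neighbourhood. Split each $\chi_k$ by a $\ft_k$-invariant partition of unity subordinate to such neighbourhoods. The resulting functions $\kappa_a$ are $\ft_j$-invariant on $U_j'$ for every $j$, so $\beta$ is basic for the shrunk atlas.
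\end{proof}

\subsection{An obstruction in codimension two}

\begin{proposition}\label{p:obs}
Let $M^n$ be closed and oriented, with a polarized atlas. Let $\omega$ be a closed basic $(n-2)$-form. Let $\zeta$ be a closed $2$-form whose integral over every map $T^2\to M$ vanishes. Then $\int_M\omega\wedge\zeta=0$.
\end{proposition}

\begin{proof}
A basic form on $U_k$ has degree at most $n-k$. Hence $\omega=0$ on $U_k$ for $k\ge3$, and $df_1\wedge\omega=0$ on $U_k'$ for $k\ge2$. Since $df_1=0$ on $U_1'$, we have $df_1\wedge\omega=0$ everywhere.

The form $(1-f_1)\omega$ has compact support in $U_2'$ and is basic for $\ft_2$. To show that its product with $\zeta$ has integral zero, we may use an invariant partition of unity and work on a finite covering where $T^2$ acts, with generators $X_1,X_2$. There we may replace $\zeta$ by its average $\bar\zeta$. The function $\bar\zeta(X_1,X_2)$ is the integral of $\zeta$ over an orbit map, so it vanishes. The contraction of the top-degree form $(1-f_1)\omega\wedge\bar\zeta$ with $X_1$ and $X_2$ is therefore zero, and so is the form itself.

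It remains to treat $f_1\omega$. The holonomy of $\ft_1$ preserves a lattice, so on a double covering of $U_1$ it is generated by a circle action, with generator $X$. Again replace $\zeta$ by its average $\bar\zeta$. The period of the closed form $\iota_X\bar\zeta$ along a loop is, up to sign, the integral of $\zeta$ over the torus swept out by the loop. So $\iota_X\bar\zeta=dh$ for an invariant function $h$. Choose an invariant 1-form $\vartheta$ with $\vartheta(X)=1$. Then $\iota_X(\bar\zeta+d(h\vartheta))=0$, and therefore
\[
\int f_1\omega\wedge\bar\zeta=-\int f_1\omega\wedge d(h\vartheta)
=\pm\int df_1\wedge\omega\wedge h\vartheta=0 .\qedhere
\]
\end{proof}

\section{Geometry of the collapses}\label{s:geo}

We recall the collapse of Cheeger and Gromov, since we need its precise form near a boundary. Let $\Pi_k$ be the orthogonal projection onto the tangent spaces of the $\ft_k$-orbits. These projections commute, by (A1). For small $\delta>0$, put $\Lambda=(\ln\delta)^2$ and
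\begin{equation}\label{e:gd}
g_\delta(v,w)=\Lambda^2\,g\bigl(\delta^{\,2\sum_kf_k\Pi_k}v,\,w\bigr).
\end{equation}

\begin{lemma}\label{l:collapse}
On a compact set where all charts are locally free, the curvature and the volume of $g_\delta$ tend to $0$ with $\delta$.
\end{lemma}

\begin{proof}
Fix a point $x$, and let $r$ be the largest index with $x\in\supp f_r$. Near $x$, the metric and all the $f_k$ are $\ft_r$-invariant. Choose a basis $X_1,\dots,X_r$ of $\ft_r$ such that $X_1,\dots,X_k$ span $\ft_k$ whenever $x\in\supp f_k$. Orthonormalize it to obtain $E_1,\dots,E_r$, and complete these to an invariant orthonormal frame $E_1,\dots,E_n$. For $a,b\le r<i$ we have
\[
[E_a,E_b]=0,\qquad [E_i,E_a]\in\operatorname{span}(E_1,\dots,E_a).
\]
Put $\phi_a=\sum_{k\ge a}f_k$. Then $\phi_1\ge\phi_2\ge\cdots$, and near $x$ we have $\phi_a=0$ for $a>r$. The frame $\hat E_a=\Lambda^{-1}\delta^{-\phi_a}E_a$ is orthonormal for $g_\delta$.

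Its structure functions are sums of terms $\Lambda^{-1}c\ln\delta$ and $\Lambda^{-1}c\,\delta^{\phi}$, where $c$ and $\phi\ge0$ are invariant functions independent of $\delta$. They are thus $O(|\ln\delta|/\Lambda)$. Their derivatives vanish along $\hat E_1,\dots,\hat E_r$, and are $O((\ln\delta)^2/\Lambda^2)$ along the other $\hat E_i$. By Koszul's formula the curvature tends to 0. Since $\phi_1\ge1$, the volume is $O(\Lambda^n\delta)$.
\end{proof}

For an atlas adapted to $Z$, all the remaining volume can be confined near $Z$. Connection forms on circle bundles are normalized to have integral 1 on the fibres.

\begin{proposition}\label{p:cost}
Suppose that $M^n$ has an atlas adapted to $Z$. Let $g_Z$ be a metric on $Z$ and $\theta$ a connection form on its normal bundle, with
\begin{equation}\label{e:bounds}
|K(g_Z)|\le1,\qquad|d\theta|\le2,\qquad|\nabla d\theta|\le1 .
\end{equation}
Then $\MinVol(M)\le C\Vol(Z,g_Z)$, where $C$ depends only on $n$.
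\end{proposition}

\begin{proof}
Remove a small open tube around $Z$. Near the boundary of the complement the only chart is the rotation, so we may assume that $g=dr^2+g_Z+\theta^2$ there. On the complement we use $g_\delta$. After rescaling $r$, it reads $dr^2+\Lambda^2g_Z+\eta^2\theta^2$ near the boundary, with $\eta=\Lambda\delta$.

On the tube we use $dr^2+a(r)^2g_Z+b(r)^2\theta^2$, with the following functions. On $[0,1]$ the function $b$ is fixed once and for all, and equals $2\pi r$ near 0. It equals $e^{-r}$ on $[1,|\ln\eta|-1]$ and $\eta$ for $r\ge|\ln\eta|+1$, and it satisfies $|b'|+|b''|\le Cb$ for $r\ge1$. The function $a$ equals 1 up to $|\ln\eta|+1$. It then increases to the constant value $\Lambda$ over an interval of length $O(\Lambda)$, with $|a'|,|a''|\le1$.

By O'Neill's formulas \cite[Ch.~9]{Be87}, the curvature on the tube is bounded in terms of
\[
\frac{|K(g_Z)|}{a^2},\quad\frac{a''}a,\quad\frac{a'^2}{a^2},\quad\frac{b''}b,\quad
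\frac{a'b'}{ab},\quad\frac{b^2|d\theta|^2}{a^4},\quad\frac{b|\nabla d\theta|}{a^3},\quad
\frac{b'|d\theta|}{a^2},\quad\frac{a'b|d\theta|}{a^3}.
\]
All these are bounded by a dimensional constant. The volume of the tube is at most $(C+O(\eta\Lambda^{n-1}))\Vol(Z,g_Z)$. Let $\delta\to0$, apply Lemma~\ref{l:collapse}, and rescale the metric by a dimensional constant.
\end{proof}

We will apply this to the following bundles. Let $\Sigma$ be a closed oriented surface and $\cV\to\Sigma$ a flat plane bundle with holonomy in $\SL_2(\Z)$. Let $Z=\cV/\Z^2$ be the associated torus bundle, with local fibre coordinates $x=(x_1,x_2)$.

A section $s$ of $Z$, which we call the \emph{slope}, defines a Hermitian line bundle $L_s\to Z$. Each local lift $\tilde s$ of $s$ to $\cV$ gives a trivialization, with angular coordinate $z\in\R/\Z$. Adding $\lambda\in\Z^2$ to the lift replaces $z$ by $z-\det(\lambda,x)$. The forms
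\begin{equation}\label{e:theta}
\theta=dz+\tilde s_1\,dx_2-\tilde s_2\,dx_1,\qquad J(s)=ds_1\wedge ds_2
\end{equation}
are globally defined. So is the pure structure of rank 3 on $L_s$ spanned by $\partial_{x_1},\partial_{x_2},\partial_z$, which is locally free outside the zero section. Note that $L_{ms}=L_s^{\otimes m}$.

\begin{lemma}\label{l:area}
There are metrics on $Z$ that satisfy \eqref{e:bounds} for the connection \eqref{e:theta} and have volume arbitrarily close to $\int_\Sigma|J(s)|$.
\end{lemma}

\begin{proof}
Fix a metric $g_0$ on $\Sigma$ and a Euclidean structure $h$ of determinant 1 on $\cV$. On the fibre product $Z\times_\Sigma Z$, with local coordinates $(p,y,x)$, consider
\[
\tau^{-4/3}g_0+\tau^{-2}h(dy,dy)+\tau^2h(dx,dx),\qquad\tau\to0 .
\]
In the coordinates $(\tau^{-2/3}p,\tau^{-1}y,\tau x)$ this metric is uniformly equivalent to the Euclidean one, and the first two derivatives of its coefficients tend to 0. The form $dy_1\wedge dx_2-dy_2\wedge dx_1$ has constant coefficients and norm $\sqrt2$.

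Embed $Z$ as the graph $y=s(p)$; this form restricts to $d\theta$. In the rescaled coordinates, $Z$ is the graph of a map whose second derivatives are $O(\tau^{1/3})$. Its second fundamental form therefore tends to 0. Hence so do its curvature and $\nabla d\theta$. Its volume is
\[
\tau^2\int_\Sigma\bigl(\tau^{-8/3}+\tau^{-10/3}|ds|^2+\tau^{-4}|J(s)|^2\bigr)^{1/2}dv_{g_0},
\]
which tends to $\int_\Sigma|J(s)|$.
\end{proof}

\section{Polarization in dimension five}\label{s:five}

\subsection{Removing singular orbits}

The next lemma, valid in every dimension, replaces a chart by smaller ones along a closed set.

\begin{lemma}\label{l:rep}
Consider an atlas and an index $k$. Let $S\subset U_k$ be closed in $U_k$, saturated, and disjoint from $\overline{U_j}$ for all $j>k$. Let $C_1,\dots,C_m\subset S$ be compact and saturated, with union $C$. Let $\fp_a$ be a nonzero locally free subsystem of $\ft_k$ over $C_a$. Assume that:
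\begin{itemize}
\item[(a)] $\fp_a$ and $\fp_b$ are comparable along $C_a\cap C_b$;
\item[(b)] every point $x$ of the closure of $S\setminus C$ in $U_k$ lies in some $U_j$, with $j<k$, such that $\ft_j$ is comparable at $x$ with each $\fp_a$ for which $x\in C_a$.
\end{itemize}
Then there is an atlas consisting of the charts of rank greater than $k$, the chart $(U_k\setminus S,\ft_k)$, restrictions of the charts of rank less than $k$, and locally free extensions of the $\fp_a$ to arbitrarily small neighbourhoods of the $C_a$.
\end{lemma}

\begin{proof}
For a compact saturated set $A\subset U_k$, let $A(\eta)$ be its open $\eta$-neighbourhood. For small $\eta$ it is saturated and relatively compact in $U_k$. Choose $\eta_0$ so that $\overline{C(\eta_0)}$ misses the charts of higher rank, and so that the $\fp_a$ extend to $C_a(\eta_0)$, locally free and comparable on overlaps.

For $j<k$, let $G_{aj}$ be the set of points of $C_a(\eta_0)\cap U_j$ where $\fp_a$ and $\ft_j$ are comparable. It is open and $\ft_k$-saturated. So $B_j=\bigcup_a(C_a\setminus G_{aj})$ is compact and saturated. By (b), the sets $U_j\setminus B_j$ cover the closure $T$ of $S\setminus C$ in $U_k$. Since $T\cap\overline{C(\eta_0)}$ is compact, the sets $U_j^*=U_j\setminus\overline{B_j(\eta)}$ still cover $T$ for small $\eta<\eta_0$. The compact set $C_a\setminus B_j(\eta)$ lies in $G_{aj}$. Hence $C_a(\eta')\cap U_j^*\subset G_{aj}$ for small $\eta'$.

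Take the $U_j^*$ for $j<k$, the $C_a(\eta')$, the set $U_k\setminus S$, and the $U_j$ for $j>k$. They cover $M$, because everything removed lies in $U_k$ and $S\subset C\cup T$. Condition (A1) holds by construction. Condition (A2) holds because every set added or removed is $\ft_k$-saturated and misses the charts of higher rank.
\end{proof}

Now let $M$ be a closed 5-manifold with an atlas of positive rank, in which no chart has a zero-dimensional orbit. Let $x$ be a singular point of $\ft_k$, with isotropy algebra $\fii$ of dimension $i$ and orbit of dimension $o=k-i$. The algebra $\fii$ acts faithfully on the normal space of the orbit, so $2i+o\le5$. Its zero set is totally geodesic of even codimension. This leaves the following possibilities.
\begin{center}
\begin{tabular}{c|c|c|l}
$k$&$i$&$o$&zero set of $\fii$ near $x$\\\hline
4&1&3&the orbit\\
3&2&1&the orbit\\
3&1&2&a 3-manifold\\
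2&1&1&the orbit, or a 3-manifold
\end{tabular}
\end{center}

We remove the singular points in order of decreasing $k$. Suppose that the charts of rank greater than $k$ are locally free. The singular set of $\ft_k$ is then disjoint from them and, after shrinking, from their closures. Its part outside $\bigcup_{j<k}U_j$ is compact.

First consider the orbits that coincide locally with the zero set of their isotropy algebra. They form a locally finite family in $U_k$; let $S$ be their union. Only finitely many of them lie in no chart of lower rank. Take these as the $C_a$, with $\fp_a$ a complement of $\fii$. Lemma~\ref{l:rep} removes $S$ and creates no singular point.

This settles the case $k=4$. For $k=3$ and $k=2$ it leaves a singular set that is a 3-dimensional submanifold.

\subsection{Singular orbits of dimension two}

Let $k=3$, and let $S$ be the remaining singular set. The orbits are hypersurfaces of $S$, so their space is a 1-manifold, possibly with boundary. Choose a compact saturated neighbourhood $C$ of $S\setminus(U_1\cup U_2)$ in $S$, bounded by finitely many two-sided orbits. Cut $C$ along finitely many further two-sided orbits, so that each piece lies in a tubular neighbourhood of an orbit. Near each piece we can then choose a subsystem $V$ of rank 2 complementary to $\fii$.

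Two planes in a 3-dimensional space meet nontrivially. This allows us to connect these choices on thin collars of the cutting orbits, as follows.
\begin{itemize}
\item Between pieces carrying $V$ and $V'$, use successively $V$, $V\cap V'$ and $V'$.
\item At a boundary orbit lying in $U_2$, use $V$ and then $V\cap\ft_2$.
\item At any other boundary orbit, which lies in $U_1$, choose a complement $V'$ of $\fii$ containing $\ft_1$. Use $V$, $V\cap V'$ and then $V'$.
\end{itemize}
All these subsystems are nonzero and locally free. Consecutive ones are comparable, and at a boundary orbit the last one is comparable with a chart of lower rank. Lemma~\ref{l:rep} therefore removes $S$.

\subsection{Singular orbits of dimension one}

Now all charts are locally free except $\ft=\ft_2$, whose singular set $Z$ is a 3-manifold foliated by circles. As Example~\ref{ex:intro} shows, the structure must be enlarged.

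\medskip\noindent\emph{Rounding the slope.}
Along $Z$, choose locally a basis $(a,b)$ of the lattice of $\ft$ with $a\in\fii$. A line complementary to $\fii$ has the form $\R(b+ya)$, and we call $y$ its slope. A change of basis replaces $y$ by $\pm y$ plus an integer. These lines therefore form a flat bundle of affine lines over $Z$.

This bundle has a flat section near each orbit, and $\ft_1$ is a flat section over $Z\cap U_1$. By an invariant partition of unity we obtain a smooth section $\sigma$ whose slope $y$ is constant along orbits, and which equals $\ft_1$ on $Z\cap\overline{U_1'}$. On the compact set $Z\cap\overline{U_1'}\cap\overline{U_2'}$, the slopes of $\ft_1$ have a common denominator $m$.

Replace the atlas by the shrunk one, and $Z$ by $Z\cap U_2'$. The function
\[
\rho=\operatorname{dist}\bigl(y,\tfrac1m\Z\bigr):Z\longrightarrow\bigl[0,\tfrac1{2m}\bigr]
\]
is well defined, is smooth where $0<\rho<\frac1{2m}$, and vanishes on $Z\cap\overline{U_1}$. Rounding $y$ to the nearest point of $\frac1m\Z$ defines a subsystem $\fp_-$ over $\{\rho<\frac1{2m}\}$. Rounding it to the nearest point of $\frac1{2m}+\frac1m\Z$ defines a subsystem $\fp_+$ over $\{\rho>0\}$. Both are locally free, and $\fp_-=\ft_1$ on $Z\cap U_1$.

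Let $c\in(0,\frac1{2m})$ be a regular value of $\rho$. Since $Z\setminus U_1$ is compact, $\Theta=\rho^{-1}(c)$ is a closed saturated surface, two-sided in $Z$. It misses the closures of all charts other than $U_2$.

\medskip\noindent\emph{A new circle near $\Theta$.}
We treat each component of $\Theta$ separately. Let $\nu$ be the normal plane bundle of $Z$, restricted to $\Theta$. The normal exponential map of $\Theta$ identifies a neighbourhood of it, equivariantly, with $I\times D(\nu)$. Here $I$ is an interval with coordinate $u$, and $Z$ corresponds to $I\times\Theta$. We choose $u$ to have the sign of $\rho-c$ on $Z$. On this neighbourhood the holonomy of $\ft$ preserves a lattice and the three distinct lines $\fii,\fp_-,\fp_+$. It is therefore contained in $\{\pm1\}$.

On the closed 3-manifold $P=\{0\}\times\partial D(\nu)$, the structure $\ft$ is locally free. The unit normal to its orbits is defined up to sign. It commutes with $\ft$, because $\ft$ consists of Killing fields. Pass to a finite normal covering of $\Theta$ on which $\ft$ is constant and the orbits are co-oriented. The induced covering of $P$ carries three commuting, pointwise independent vector fields. It is thus a 3-torus acting on itself.

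This torus contains the rotation of the fibres of $\nu$, which is generated by $\fii$. So it acts on the pull-back of $I\times D(\nu)$, linearly on the discs and trivially on $I$. We obtain a pure structure $\hat\ft\supset\ft$ of rank 3 near $\Theta$, with finite holonomy and with singular set $I\times\Theta$. Choose a subsystem $\fq$ with $\hat\ft=\ft\oplus\fq$.

Average the metric under $\hat\ft$ and patch it with the old one by a $\hat\ft$-invariant cut-off. The result is still $\ft$-invariant, and it is $\hat\ft$-invariant on a smaller tube of the same form. We add this tube to the atlas as a chart, and rescale $u$ so that its singular set is $S=(-6,6)\times\Theta$.

\medskip\noindent\emph{End of the proof of Theorem~\ref{th:5}.}
Apply Lemma~\ref{l:rep} with $k=3$ and the following data.
\begin{center}
\begin{tabular}{c|ccccc}
range of $u$&$[-5,-3]$&$[-3,-1]$&$[-1,1]$&$[1,3]$&$[3,5]$\\\hline
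subsystem&$\fp_-$&$\fp_-\oplus\fq$&$\fq$&$\fq\oplus\fp_+$&$\fp_+$
\end{tabular}
\end{center}
These subsystems meet $\fii$ trivially, and consecutive ones are comparable. Condition (b) holds because $\fp_\pm\subset\ft$.

In the resulting atlas, the only singular points are those of a restriction of $\ft$. They form a set $S'\subset Z$. The three middle subsystems are not comparable with $\ft$, so by (A1) the set $S'$ misses $[-3,3]\times\Theta$. We can therefore define a subsystem $\fp$ over $S'$ by taking $\fp_-$ where $\rho<c$ and $\fp_+$ where $\rho>c$.

At a point of $S'$, a chart of rank 1 is contained in $\ft$. It is thus either the old chart $\ft_1$, or one of the new charts $\fp_\pm$ on the side $\pm u>0$. In each case it coincides with $\fp$. Shrink the atlas, and apply Lemma~\ref{l:rep} once more, with $k=2$, the subsystem $\fp$, and a compact saturated neighbourhood of $S'\setminus U_1$ in $S'$. The resulting atlas is polarized.\qed

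\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Let $i_0<1$ be a constant for which (2) implies the existence of an F-structure of positive rank \cite{CG90}. Let $v_0$ be the volume of a ball of radius $i_0$ in the unit sphere $S^5$. Then (1) implies (2) by volume comparison, and (2) implies (3) by Theorem~\ref{th:5}. Lemma~\ref{l:collapse} shows that (3) implies (4), and (4) clearly implies (1).
\end{proof}

\section{Examples}\label{s:ex}

Let $\Gamma$ be the commutator subgroup of $\SL_2(\Z)$. It has index 12, it is freely generated by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$, and $R=\Gamma\backslash\mathbb H^2$ is a once-punctured torus. Let $\cV\to R$ be the flat plane bundle with holonomy $\Gamma$, and let $Y=\cV/\Z^2$. The manifold $Y$ has the homotopy type of a 3-complex. By Lemma~\ref{l:zeta}, it carries a closed form
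\[
\zeta=\xi_1\wedge dx_2-\xi_2\wedge dx_1,
\]
where $\xi$ is a closed $\cV$-valued 1-form on $R$. This form is not exact, but its integral over every map $T^2\to Y$ vanishes.

\subsection{A six-dimensional manifold}

\noindent\emph{The singular stratum.}
A map $f:\Sigma\to Y$ from a surface determines a flat bundle over $\Sigma$, still written $\cV$. It also determines the torus bundle $Z=\cV/\Z^2$, a section $s$ of $Z$, and a fibre-preserving map $\phi:Z\to Y$. We have $J(s)=f^*(dx_1\wedge dx_2)$.

Choose $c'\in H_2(Y;\Z)$ with $\zeta(c')\ne0$. Fibrewise inversion changes the sign of $\zeta$ and preserves $dx_1\wedge dx_2$. Subtracting from $c'$ its image under this inversion, we obtain a class represented by a closed connected oriented surface $f:\Sigma\to Y$ with
\begin{equation}\label{e:f}
\int_\Sigma f^*\zeta\ne0,\qquad\int_\Sigma J(s)=0 .
\end{equation}

We make three adjustments, none of which affects \eqref{e:f}. First, retract the complement of a disc $\Delta$ onto a graph. After this homotopy, $f$ has rank at most 1 outside a compact subset of the interior of $\Delta$. We also arrange that $f$ maps a small disc in $\Delta$ to a point of the zero section. Second, take there a connected sum with a surface of genus 2 mapped into the zero section, whose fundamental group maps onto $\Gamma$. Third, multiply $s$ by 12.

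Let $\Sigma_0$ be the connected sum of $\Delta$ and the surface of genus 2, and put $L=L_s$. Then:
\begin{itemize}
\item $J(s)$ is supported in the interior of $\Sigma_0$;
\item over $\Sigma_0$, the holonomy group is $\Gamma$ and $s$ has a lift $\tilde s$ to $\cV$;
\item the Euler class $e$ of $L$ is divisible by 12.
\end{itemize}
From \eqref{e:theta} we get
\[
d\theta\wedge\phi^*\zeta=-f^*\zeta\wedge dx_1\wedge dx_2,\qquad
d\theta\wedge d\theta=2J(s)\wedge dx_1\wedge dx_2 .
\]
Hence
\begin{equation}\label{e:e}
\int_Ze\wedge\phi^*\zeta\ne0,\qquad\int_Ze^2=0 .
\end{equation}

\noindent\emph{Closing up.}
Choose a closed connected oriented surface $F\to Y$ with $12[F]=\phi_*(e\cap[Z])$. Let $L_0\to T^2$ be the line bundle of Euler number 12. Both $(Z,L)$ and $(F\times T^2,L_0)$ define classes in the oriented bordism group $\Omega_4(Y\times\mathbb{CP}^\infty)$.

For a connected complex $T$, a class in $\Omega_4(T)$ is determined by its signature and its image in $H_4(T;\Z)$ \cite{CF64}. Both signatures vanish; for $Z$, this is because its tangent bundle is pulled back from $\Sigma$. The image in homology has three components, obtained by capping with $1$, $e$ and $e^2$. They lie in $H_4(Y)=0$, in $H_2(Y)$ and in $H_0(Y)$. They agree for the two manifolds, by the choice of $F$ and by \eqref{e:e}.

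So there is a connected bordism $W^5\to Y$ from $Z$ to $F\times T^2$, with a circle bundle $P\to W$ that extends the unit circle bundles $S(L)$ and $F\times S(L_0)$.

The nilmanifold $S(L_0)$ is a $T^2$-bundle over a circle, with monodromy $\left(\begin{smallmatrix}1&\pm12\\0&1\end{smallmatrix}\right)$, and the rotation of $L_0$ is tangent to its tori. This matrix lies in $\Gamma$, so it is a product of commutators. Hence $S(L_0)$ bounds a $T^2$-bundle $X_0$, with linear holonomy, over a compact oriented surface. Put
\[
M=D(L)\ \cup\ P\ \cup\ (F\times X_0).
\]
This is a closed connected orientable 6-manifold. It has an atlas adapted to $Z$, with two charts. One is the rotation on $D(L)\cup P$, extended over a collar in $F\times X_0$. The other is the structure of rank 2 on the interior of $F\times X_0$.

There is a smooth map $\Phi:M\to Y$ that factors through $Z$, $W$ and $F$ on the three pieces. The form $\Phi^*\zeta$ is basic for this atlas. By Lemma~\ref{l:res} and \eqref{e:e},
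\begin{equation}\label{e:p1}
\int_Mp_1(M)\wedge\Phi^*\zeta\ne0 .
\end{equation}

\begin{proposition}\label{p:nopol}
$M$ admits no polarized F-structure.
\end{proposition}

\begin{proof}
Otherwise $p_1(M)$ would have a representative that is basic for a polarized atlas, by Lemma~\ref{l:conn}. The form $\Phi^*\zeta$ has integral zero over every torus. So Proposition~\ref{p:obs} would contradict \eqref{e:p1}.
\end{proof}

\subsection{Vanishing of the minimal volume}

The manifold $M$ is now fixed. We change the singular stratum inside it, so as to make the area of the slope small.

\begin{proposition}\label{p:zero}
$\MinVol(M)=0$.
\end{proposition}

\begin{proof}
Fix $\eta>0$. Let $r\in[0,4]$ be the radial coordinate on $D(L)$. Remove a thin collar from $\Sigma_0$ to obtain a surface $\Sigma_1$ whose interior still contains $\supp J(s)$. The lift $\tilde s$ trivializes $L$ over $\Sigma_0$. The part of $D(L)$ lying over $\Sigma_0$ is therefore the flat torus bundle $\cV/\Z^2$ over the 4-manifold $N=\Sigma_0\times D^2$.

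\medskip\noindent\emph{The new surface.}
Apply Lemma~\ref{l:match} to $\Sigma_1$. It gives disjoint discs $D_j^\pm$, outside which $\int|J(s)|<\eta$. It also gives paths $c_j$ along which parallel transport maps $\tilde s(D_j^+)$ onto $\tilde s(D_j^-)$.

Since $\dim N=4$, we can lift the $c_j$ to disjoint embedded arcs in $\operatorname{int}\Sigma_1\times\{r<1\}$ that meet $\Sigma_0\times\{0\}$ only at their endpoints. Attach to $\Sigma_0\times\{0\}$ a thin tube along each arc, compatibly with the orientation. This gives an embedded oriented surface $\Sigma_0'\subset N$. It is obtained from $\Sigma_0$ by replacing each pair $D_j^\pm$ with an annulus $A_j$.

Over $A_j$ the bundle $\cV$ is trivialized by transport along $c_j$. In this trivialization, $\tilde s$ maps both boundary circles of $A_j$ diffeomorphically onto the same curve. Since $J(s)$ has opposite signs on $D_j^+$ and $D_j^-$, these two maps extend to a map from $A_j$ to this curve. On $A_j$ the extension has rank at most 1.

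Smooth the resulting section in thin neighbourhoods of the circles $\partial A_j$, keeping its derivative bounded. We obtain a section $\tilde s'$ over $\Sigma_0'$ that equals $\tilde s$ outside $\Sigma_1$. Put $\Sigma'=(\Sigma\setminus\Sigma_0)\cup\Sigma_0'$. The resulting slope $s'$ on $\Sigma'$ satisfies
\[
\int_{\Sigma'}|J(s')|<2\eta .
\]

\noindent\emph{The new stratum.}
Let $Z'\subset M$ be the union of the part of $Z$ over $\Sigma\setminus\Sigma_0$ and of the tori over $\Sigma_0'\subset N$. It is the torus bundle $\cV/\Z^2$ over $\Sigma'$.

The surface $\Sigma_0'$ is homologous to $\Sigma_0\times\{0\}$ relative to the boundary, so its relative normal Euler number is zero. The standard framing near the boundary therefore extends to a tubular neighbourhood $\Sigma_0'\times D^2\subset N$. Lift this neighbourhood to $M$ using the flat connection. Over $\Sigma_0'$, trivialize $L_{s'}$ by $\tilde s'$. As $\tilde s'=\tilde s$ near the boundary, this identifies a tubular neighbourhood of $Z'$ with a disc bundle in $L_{s'}$.

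Let $r'\in[0,3\epsilon)$ be its radial coordinate. Let $Q\subset M$ be the compact set lying over $\Sigma_1\times\{r\le1\}$. We may assume that, outside $Q$, the new tube coincides with $\{r<3\epsilon\}$ and has the same coordinates.

\medskip\noindent\emph{The new atlas.}
Keep the old charts on $M\setminus\{r\le3\}$, and add the following:
\begin{enumerate}
\item the rotation of $L_{s'}$ on $\{r'<2\epsilon\}$;
\item the rank 3 structure of $L_{s'}$ on $\{\epsilon<r'<3\epsilon\}$;
\item the rank 3 structure of $L_s$ on $\{r<4\}\setminus(Q\cup\{r'\le\epsilon\})$;
\item the fibre translations $\partial_{x_1},\partial_{x_2}$ over $\operatorname{int}\Sigma_0\times\{r<2\}\subset N$, outside $\{r'\le2\epsilon\}$.
\end{enumerate}
These charts cover $M$. Charts (2) and (3) agree where they overlap. Charts (1) and (4) and the old rotation are pairwise disjoint, and each is contained in (2) or (3) wherever it meets them. Each overlap is saturated for both of its charts. So we have an F-structure, and with an invariant metric \cite[\S1]{CG86} an atlas adapted to $Z'$.

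By Proposition~\ref{p:cost} and Lemma~\ref{l:area}, $\MinVol(M)\le2C\eta$. The constant $C$ does not depend on $\eta$, which was arbitrary.
\end{proof}

\subsection{Higher dimensions}\label{s:high}

\begin{proof}[Proof of Theorem~\ref{th:6}]
Propositions~\ref{p:nopol} and~\ref{p:zero} give the case $n=6$. For $n\ge8$, let $H$ be a closed oriented hyperbolic manifold of dimension $n-6$. Product metrics show that $\MinVol(M\times H)=0$.

Suppose that $M\times H$ has a polarized atlas. By Lemmas~\ref{l:conn} and~\ref{l:hyp}, after shrinking, the product of $p_1(M\times H)$ with the volume class of $H$ has a basic representative $\omega$. Its degree is $n-2$, so $\int\omega\wedge\Phi^*\zeta=0$ by Proposition~\ref{p:obs}. But this integral is $\Vol(H)$ times the nonzero number \eqref{e:p1}.
\end{proof}

The same pieces justify Remark~\ref{rq:dim}. The local $T^2$-action on $X_0$ extends over $D(L_0)$ without fixed points, so $X=D(L_0)\cup X_0$ is a closed 4-manifold with an F-structure of positive rank. It also has an atlas adapted to the zero section, and Lemma~\ref{l:res} gives $\int_Xp_1=\pm12$. A basic form of top degree vanishes for a polarized atlas. By Lemmas~\ref{l:conn} and~\ref{l:hyp}, neither $X$ nor $X\times H$, for $H$ hyperbolic of dimension at least 2, has a polarized F-structure.

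\appendix
\section{Appendix: two properties of the modular group}

We keep the notation $\Gamma$, $R$, $\cV$ and $Y$ of Section~\ref{s:ex}. The first lemma uses the fact that $\Gamma$ has only one cusp.

\begin{lemma}\label{l:zeta}
There is a closed $\cV$-valued $1$-form $\xi$ on $R$ such that $\zeta=\xi_1\wedge dx_2-\xi_2\wedge dx_1$ is not exact on $Y$, and has integral zero over every map $T^2\to Y$.
\end{lemma}

\begin{proof}
The surface $R$ retracts onto a wedge of two circles, and $\Gamma$ fixes no nonzero vector. So $H^1(R;\cV)$ has dimension 2. The Leray--Serre spectral sequence of $Y\to R$ has only two columns, so $[\xi]\mapsto[\zeta]$ is injective.

Consider a map $T^2\to Y$. Since $\Gamma$ is free, the image of $\pi_1T^2$ in $\Gamma$ is cyclic. So $\pi_1T^2$ has a basis whose first element maps to a vector $v$ in the fibre group $\Z^2$. The second projects to a loop $\gamma$ in $R$, along which $v$ is parallel. As $Y$ is aspherical, the map is homotopic to one swept out by closed geodesics of direction $v$ in the fibres over $\gamma$. The integral of $\zeta$ is therefore $\pm\int_\gamma\det(\xi,v)$.

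This vanishes if $v=0$ or if $\gamma$ is null-homotopic. Otherwise the holonomy of $\gamma$ is unipotent, and $v$ spans its fixed line. Since $R$ has one cusp, $\gamma$ is freely homotopic to a power of the loop around it. All these integrals are thus multiples of a single linear functional of $[\xi]$. Choose $[\xi]\ne0$ in its kernel.
\end{proof}

The second lemma uses the ergodicity of the linear action of $\Gamma$ on $\R^2$. This is equivalent to the ergodicity of the horocycle flow on $\Gamma\backslash\SL_2(\R)$, which holds because $\Gamma$ is a lattice \cite{Mo66}. The proof is Hopf's classical exhaustion argument.

\begin{lemma}\label{l:match}
Let $\Sigma_1$ be a compact connected oriented surface, with a flat plane bundle whose holonomy group is $\Gamma$. Let $\tilde s$ be a smooth section such that $J=d\tilde s_1\wedge d\tilde s_2$ has integral zero. For every $\eta>0$ there are finitely many disjoint closed discs $D_j^\pm$ in the interior of $\Sigma_1$, and paths $c_j$ from $D_j^+$ to $D_j^-$, such that:
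\begin{enumerate}
\item on $D_j^\pm$, the section $\tilde s$ is an embedding in a flat trivialization, and $\pm J>0$;
\item parallel transport along $c_j$ maps $\tilde s(D_j^+)$ onto $\tilde s(D_j^-)$;
\item the integral of $|J|$ outside the discs is less than $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The open sets $\{J>0\}$ and $\{J<0\}$ have the same measure for $|J|$. Up to null sets, each is a countable disjoint union of open discs on which $\tilde s$ is an embedding. Trivialize the bundle on each disc by transport from a base point. Then parallel transport between any two discs realizes every element of $\Gamma$.

Enumerate as $h_1,h_2,\dots$ the partial maps $\tilde s^{-1}\circ\gamma\circ\tilde s$, with $\gamma\in\Gamma$, from a positive disc to a negative disc. They preserve the measure. At step $j$, match $p$ with $h_j(p)$ whenever neither point has been matched before. The two sets of points that are never matched have equal measure, and no $h_j$ sends a point of the first into the second. By ergodicity they are null.

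We can therefore choose finitely many compact sets $K_j$, with $K_j$ in the domain of $h_j$, such that the $K_j$ and $h_j(K_j)$ are pairwise disjoint and miss less than $\eta/2$ of the measure. Enlarge the $K_j$ to open sets with the same disjointness property. By Vitali's theorem, these open sets contain finitely many disjoint closed discs that miss less than $\eta/4$ of their total measure. Take these discs and their images under the $h_j$.
\end{proof}

\end{document}
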